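\documentclass[a4paper,reqno,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\def\g{\gamma}\def\e{\varepsilon}\def\i{^{-1}}\def\<{\langle}\def\>{\rangle}
\def\bG{\mathbf G}\def\bT{\mathbf T}\def\bM{\mathbf M}\def\bH{\mathbf H}
\def\kk{\mathbf k}\def\tW{\tilde W}\def\tS{\tilde{\mathbb S}}
\def\CI{\mathcal I}\def\CK{\mathcal K}\def\CP{\mathcal P}\def\CO{\mathcal O}
\def\CB{\mathcal B}\def\CC{\mathcal C}\def\CU{\mathcal U}
\def\fa{\mathfrak a}\def\fc{\mathfrak c}\def\fh{\mathfrak h}
\def\Fl{\mathrm{Fl}}\def\ssc{\mathrm{sc}}\def\ad{\mathrm{ad}}\def\af{\mathrm{af}}
\def\Ad{\operatorname{Ad}}\def\pos{\operatorname{pos}}\def\dfc{\operatorname{def}}
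\def\st{\operatorname{st}}\def\Top{\Sigma^{\mathrm{top}}}

\begin{document}
\title{Affine Lusztig varieties in arbitrary characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compare affine Lusztig varieties with affine Deligne--Lusztig varieties for every connected reductive group, with no restriction on the residue characteristic or on ramification. The two families have the same nonemptiness pattern, and we give a closed formula for the difference of their dimensions. In the same generality, affine Lusztig varieties in the affine Grassmannian are equidimensional, and the number of their irreducible components modulo the centralizer is a weight multiplicity, as Chi conjectured for split groups.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Lusztig varieties and their affine analogs}
A Lusztig variety consists of the Borel subgroups of a reductive group that have a prescribed relative position to their conjugates under a given element. Using a Frobenius map in place of the element gives a Deligne--Lusztig variety. Both constructions make sense for loop groups.

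Let $L$ be a complete discretely valued field with algebraically closed residue field $\kk$. Let $\bG$ be a connected reductive group over $L$ and $\breve G=\bG(L)$. Let $\CI$ be an Iwahori subgroup, $\CK\supset\CI$ a special parahoric subgroup, and $\tW$ the Iwahori--Weyl group. For a regular semisimple $\g\in\breve G$, an element $w\in\tW$ and a dominant coweight $\mu$, the \emph{affine Lusztig varieties} are
\[
Y_w(\g)=\{g\CI;\ g\i\g g\in\CI\dot w\CI\},\qquad
Y_\mu(\g)=\{g\CK;\ g\i\g g\in\CK t^\mu\CK\}.
\]
They go back to Lusztig and to Kottwitz and Viehmann \cite{KV}, and they are the geometric counterparts of orbital integrals of Hecke functions.

Following He \cite{He}, let $\bG'$ be a group \emph{associated with} $\bG$, that is, a residually split group over $\mathbb F_q(\!(\e)\!)$ with the same Iwahori--Weyl group. Let $[b]$ be the $\sigma$-conjugacy class of $\bG'$ with the same Kottwitz invariant $\kappa(\g)$ and Newton point $\nu_\g$ as $\g$. Replacing $g\i\g g$ by $g\i b\sigma(g)$ defines the affine Deligne--Lusztig varieties $X_w(b)$ and $X_\mu(b)$, on which the $\sigma$-centralizer $J_b$ acts.

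\subsection{Earlier work}
Assume that $\operatorname{char}\kk$ does not divide the order of the relative Weyl group. He \cite[Theorem 1.1]{He} proved that $Y_w(\g)\ne\emptyset$ if and only if $X_w(b)\neq\emptyset$, and that then $\dim Y_w(\g)=\dim X_w(b)+\dim Y_\g$. Here $Y_\g$ is an affine Springer fiber of a Levi subgroup. The dimension of affine Springer fibers was found by Kazhdan--Lusztig \cite{KL} and Bezrukavnikov \cite{Be} in equal characteristic. In mixed characteristic it was found by Chi \cite{Chi24}, for essentially tamely ramified groups when $\operatorname{char}\kk$ is not bad.

For split groups in equal characteristic, again with a restriction on $\operatorname{char}\kk$, Bouthier and Chi computed $\dim Y_\mu(\g)$, and Chi proved by a global argument that $Y_\mu(\g)$ is equidimensional; see \cite{Chi22} and also \cite{Wang}. Chi conjectured that the number of its components modulo the centralizer is a weight multiplicity \cite[Conjecture 3.9.8]{Chi22}. For top-dimensional components, split groups, and $\operatorname{char}\kk$ prime to the order of the Weyl group, this was obtained by He \cite{He25} for integral Newton points and by Shimada \cite{Sh} for all Newton points.

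\subsection{Main result}
We remove all these hypotheses. Let $\bT$ be the centralizer of a maximal split torus, let $\bT_\g$ be the maximal torus containing $\g$, and put $\breve T_\g=\bT_\g(L)$. Write $a(\cdot)$ for the Artin conductor of the rational character group of a torus, and $v$ for the normalized valuation. Set
\[
d(\g)=v\bigl(\det(1-\Ad\g\mid\mathfrak g/\mathfrak t_\g)\bigr),\qquad
\delta(\g)=\tfrac12\bigl(d(\g)+a(\bT)-a(\bT_\g)\bigr).
\]
Let $\rho$ be the half sum of the positive roots, $\dfc(b)$ the defect of $b$, and $\Top$ the set of top-dimensional irreducible components.

\begin{theorem}\label{main}
Let $\bG$ be any connected reductive group over $L$, let $\g\in\breve G$ be regular semisimple, and let $w\in\tW$.
\begin{enumerate}
\item $Y_w(\g)\neq\emptyset$ if and only if $X_w(b)\neq\emptyset$.
\item In this case,
\[
\dim Y_w(\g)=\dim X_w(b)+\<\nu_\g,\rho\>+\tfrac12\dfc(b)+\delta(\g).
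\]
\item We have $\sharp\bigl(\breve T_\g\backslash\Top Y_w(\g)\bigr)\ge\sharp\bigl(J_b\backslash\Top X_w(b)\bigr)$. Equality holds if all elements of $\Top X_w(b)$ have very special parahoric stabilizers in $J_b$.
\end{enumerate}
\end{theorem}

Part (2) contains the dimension formula for the affine Springer fibers of all loop groups, including wildly ramified groups and bad characteristics.

Let $\Sigma$ be the reduced root system of the affine Weyl group of $\breve G$. Let $m_\mu(\lambda)$ be the multiplicity of the weight $\lambda$ in the simple module of highest weight $\mu$ for the complex semisimple Lie algebra with root system $\Sigma^\vee$. For split $\bG$ this is a weight multiplicity of the dual group. Let $\lambda_\g$ be the smallest dominant coweight with $\kappa(\lambda_\g)=\kappa(\g)$ and $\nu_\g\le\lambda_\g$.

\begin{theorem}\label{gr}
In the same generality, $Y_\mu(\g)\ne\emptyset$ if and only if $\kappa(\mu)=\kappa(\g)$ and $\nu_\g\le\mu$. In this case:
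\begin{enumerate}
\item $Y_\mu(\g)$ is equidimensional of dimension $\<\mu,\rho\>+\delta(\g)$;
\item $\breve T_\g$ has exactly $m_\mu(\lambda_\g)$ orbits on the set of its irreducible components.
\end{enumerate}
\end{theorem}

To our knowledge, equidimensionality is new in mixed characteristic even for split groups. Part (2) is new for nonsplit groups and in small characteristic. The remaining hypothesis on $\g$ cannot be weakened to regularity (Remark \ref{sharp}). We do not compare the cohomology of the two families, and for general $w$ we do not compare components of lower dimension.

\subsection{Strategy}
As in \cite{He}, Deligne--Lusztig reduction leaves only elements of minimal length. Our treatment of these is different. A form of the Weyl integration formula relates $Y_w(\g)$ to the fibers of the Steinberg map on $\CI\dot w\CI$, and Krull's theorem then bounds the dimension of every component from below. For $w=t^\mu c$, with $c$ a Coxeter element and $\mu$ very regular, we compute these fibers exactly on a version of Steinberg's cross-section. This one computation forces the lower bound to be sharp for all minimal length elements.

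The link between dimension formulas and flatness of the Chevalley map on arc spaces is due to Bouthier, Kazhdan and Varshavsky \cite{BKV}; see \cite{NV} for mixed characteristic. Those papers treat Lie algebras, with restrictions on the characteristic. The use of very special parahoric subgroups to count components follows \cite{HNY,He25,Sh}.

\section{Preliminary}

\subsection{Notation}
Let $\CO$ be the valuation ring of $L$, $\e$ a uniformizer, and $\Gamma$ the absolute Galois group. We extend $v$ to $\bar L$. If $\operatorname{char}\kk>0$, we work with perfect schemes. Recall that $\bG$ is quasi-split, that $H^1(L,-)$ vanishes on tori, and that the norm map of a finite separable extension of $L$ is surjective.

Let $\fa$ be the alcove of $\CI$, taken in the apartment $V$ of $\bT$, and let $\Fl=\breve G/\CI$. Write $\tW=W_\af\rtimes\Omega$, with simple reflections $\tS$, and let $\kappa$ be the projection of $\tW$ or $\breve G$ to $\Omega$. A subset $K\subset\tS$ is \emph{spherical} if $W_K$ is finite. It then gives a parahoric subgroup $\CP_K$ and a longest element $w_K$. The vertex $v_0$ of $\CK$ is the origin of $V$, so that $\tW=X_*(\bT)_\Gamma\rtimes W_0$. The dominant chamber is the one containing $\fa$.

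An element $t\in\bT(L)$ acts on $V$ as the translation by $\nu(t)$, where $\<\nu(t),\lambda\>=-v(\lambda(t))$ for all characters $\lambda$. The same formula defines a rational cocharacter $\nu(\g)$ of $\bT_\g$, and $\nu_\g$ is its dominant conjugate.

For $x\in\tW$, define $\nu_x$ by $x^n=t^{n\nu_x}$ for sufficiently divisible $n$, and let $\bar\nu_x$ be its dominant conjugate. The element $x$ is \emph{straight} if $\ell(x^n)=n\ell(x)$ for all $n>0$; then $\ell(x)=\<\bar\nu_x,2\rho\>$. By \cite[Theorems 3.3 and 3.8]{HN14}, straight elements with the same $(\kappa(x),\bar\nu_x)$ are conjugate, and are related by length-preserving conjugations by elements of $\tS\cup\Omega$. Let $r$ be the dimension of the span of the coroots in $V$. Let $f(w)$ be the dimension of the subspace of this span fixed by the finite part of $w$. If the straight element $x$ represents $[b]$, then $\dfc(b)=r-f(x)$ \cite[\S1.9]{Ko}.

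\subsection{Reduction to absolutely simple groups}\label{simple}
Let $\Fl^0=\breve G_\ssc/\CI_\ssc$ be the neutral component of $\Fl$, and let $\bH$ be the preimage of $\bT_\g$ in $\bG_\ssc$. The Kottwitz map $\breve T_\g\to X_*(\bT_\g)_\Gamma$ is surjective with connected kernel, and the sequence $X_*(\bH)_\Gamma\to X_*(\bT_\g)_\Gamma\to\Omega\to0$ is exact. So $Y_w(\g)$ is a disjoint union of translates of $Y_w(\g)\cap\Fl^0$. Moreover, the $\breve T_\g$-orbits of components of the former correspond to the $\bH(L)$-orbits of components of the latter.

The intersection is empty unless $\kappa(w)=\kappa(\g)$, and then it depends only on the adjoint images of $w$ and $\g$. The numerical invariants in our theorems also depend only on the adjoint data. They are compatible with products and, by the induction formula for conductors, with Weil restriction. We may therefore assume, whenever convenient, that
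\begin{equation}\label{plus}
\bG_\ad\text{ is absolutely simple and }\bG=(\bT_\ssc\times\bG_\ssc)/Z(\bG_\ssc).
\end{equation}
Indeed, this group has the induced torus $\bT_\ssc$ as its center, so $\breve G\to\breve G_\ad$ is onto. Its derived group is $\bG_\ssc$. The fundamental weights extend to characters $\omega_i$ of $\bT$, indexed by the set $\Delta$ of absolute simple roots and permuted by $\Gamma$. They give $\bT\cong\bT_\ssc\times\bT_\ad$. In particular $X_*(\bT)_\Gamma$ is torsion free, so $\bG'$ may be taken split, with root system $\Sigma$.

\subsection{Deligne--Lusztig reduction}\label{DL}
Let $s\in\tS$. If $\ell(sws)=\ell(w)$, then $Y_w(\g)\cong Y_{sws}(\g)$. If $\ell(sws)<\ell(w)$, then $Y_w(\g)$ is the disjoint union of a $\mathbb G_m$-bundle over $Y_{sw}(\g)$ and an $\mathbb A^1$-bundle over $Y_{sws}(\g)$. These maps are $\breve T_\g$-equivariant. The same holds for $X_w(b)$ up to universal homeomorphism. See \cite[Propositions 6.1 and 6.2]{He}; the proof uses only the Tits system.

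We call $(u,x,K)$ a \emph{standard triple} if the following hold:
\begin{itemize}
\item $x$ is straight, $K$ is spherical, $x$ is minimal in $W_KxW_K$, and $xKx\i=K$;
\item $u\in W_K$ has minimal length in its $\Ad(x)$-twisted conjugacy class, and its support meets every $\Ad(x)$-orbit in $K$.
\end{itemize}
By \cite[Propositions 2.4 and 2.7]{HN14}, every element of $\tW$ can be brought to such a product $ux$ by simple conjugations that do not increase the length.

Iterating the reduction, we obtain a finite set of \emph{paths} $p$ starting at $w$, each ending in a standard triple, and a decomposition $Y_w(\g)=\bigsqcup_pY_p$. If $p$ ends in $(u,x,K)$, then $Y_p$ is an iterated bundle over $Y_{ux}(\g)$, with $\ell_I$ fibers $\mathbb G_m$ and $\ell_{II}$ fibers $\mathbb A^1$. Multiplication by a reflection changes $f$ by at most one, so
\begin{equation}\label{path}
\ell(w)=\ell(u)+\ell(x)+\ell_I+2\ell_{II},\qquad f(ux)\le f(w)+\ell_I.
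\end{equation}
The same paths decompose $X_w(b)$.

\subsection{Affine Deligne--Lusztig varieties}\label{ADLV}
Let $C$ be the straight conjugacy class corresponding to $[b]$. We use two known results.
\begin{enumerate}
\item[(a)] \emph{For a standard triple, $X_{ux}(b)\neq\emptyset$ if and only if $x\in C$. In this case it has pure dimension $\ell(u)$, and $J_b$ permutes its components transitively, with stabilizer a parahoric subgroup of type $K$.}
\end{enumerate}
See \cite[Theorem 4.8 and its proof]{He14} and \cite[\S3.1]{ZZ}. Thus the data on $X_w(b)$ in Theorem \ref{main} depend only on the paths, and we are free to choose $\bG'$ and $q$.
\begin{enumerate}
\item[(b)] \emph{Let $\bG'$ be split. Then $X_\mu(b)\ne\emptyset$ if and only if $\kappa(\mu)=\kappa(b)$ and $\nu_b\le\mu$ \cite{RR,Ga}. In this case $\dim X_\mu(b)=\<\mu-\nu_b,\rho\>-\frac12\dfc(b)$ \cite{GHKR,Vi}, and all top-dimensional components have very special stabilizers \cite{HZZ}. The number of $J_b$-orbits of top-dimensional components is $m_\mu(\lambda_b)$, where the coweight $\lambda_b$ depends only on $[b]$ \cite{Nie,ZZ}.}
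\end{enumerate}
As observed in \cite{Sh}, it follows that $m_\mu(\lambda_b)\neq0$ exactly for the $\mu$ allowed in (b). So the dominant conjugate of $\lambda_b$ is the smallest of them, which is $\lambda_\g$.

\subsection{Finiteness}
For a finite union $\CC$ of $\CI$-double cosets, put $Y_\CC(\g)=\{g\CI;\ g\i\g g\in\CC\}$.

\begin{lemma}\label{finite}
$Y_\CC(\g)$ is locally of finite type. Its irreducible components are of finite type and form finitely many $\breve T_\g$-orbits. We have $Y_\CC(\g')=Y_\CC(\g)$ for all $\g'\in\breve T_\g$ close to $\g$.
\end{lemma}

\begin{proof}
Let $E/L$ be a finite Galois extension splitting $\bT_\g$. Let $g\CI\in Y_\CC(\g')$. Take an Iwasawa decomposition $g=hnk$ over $E$, with $h\in\bT_\g(E)$, $n\in\mathbf N(E)$ and $k$ in a fixed bounded set. Then $\g'^{-1}n\i\g'n$ is bounded. This expression defines an automorphism of the variety $\mathbf N$, so $n$ is bounded, uniformly for $\g'$ near $\g$.

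Thus $gv_0$ is at bounded distance from the apartment of $\bT_\g$ in the extended building over $E$. Its projection to this apartment is Galois fixed, and $\breve T_\g$ acts properly and cocompactly on the Galois fixed points. Hence $Y_\CC(\g')\subset\breve T_\g Z_0$ for a fixed projective $Z_0\subset\Fl$, which we may take stable under the parahoric subgroup of $\breve T_\g$. The translates of $Z_0$ form a locally finite family. This gives the first two assertions. An open subgroup of $\breve T_\g$ acts trivially on $Z_0$, hence on $\breve T_\g Z_0$, which gives the last.
\end{proof}

\section{Lusztig varieties}

\subsection{Dimensions}
In this section, $\CB$ is the flag variety of an adjoint group over an arbitrary algebraically closed field, and $(W,\mathbb S)$ is its Weyl group, with longest element $w_0$. Let $g$ be an automorphism of the group, inducing $\theta$ on $(W,\mathbb S)$. Put
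\[
\CB_u(g)=\{B\in\CB;\ \pos(B,gB)=u\},\qquad \CB_{\le u}(g)=\textstyle\bigcup_{u'\le u}\CB_{u'}(g).
\]
The Springer fiber $\CB_1(g)$ is nonempty \cite[7.2]{St68}. We call $g$ \emph{regular} if it is finite. An element $u$ has \emph{full support} if its support meets every $\theta$-orbit in $\mathbb S$. A \emph{Coxeter element} is a product of one simple reflection from each orbit.

Parts (1), (2) and (3) of the next lemma are due to Lusztig \cite[Corollary 5.7]{Lu}, He \cite[Proposition 5.1]{He} and Springer (see \cite{EG}), respectively. We recall why they hold in every characteristic.

\begin{lemma}\label{lus}
\begin{enumerate}
\item If $u$ has full support and minimal length in its $\theta$-conjugacy class, then $\CB_u(g)$ is empty or of pure dimension $\ell(u)$.
\item For all $u$, $\dim\CB_u(g)\le\ell(u)+\dim\CB_1(g)$.
\item If $g$ is regular, then $\CB_u(g)$ is nonempty, of pure dimension $\ell(u)$, and dense in $\CB_{\le u}(g)$.
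\end{enumerate}
\end{lemma}

\begin{proof}
(1) After cyclic shifts, we may assume that some product $u\theta(u)\cdots\theta^k(u)$ is divisible by $w_0$ in the braid monoid \cite[\S\S3 and 5]{HN12}. It suffices to show that the graph of $g$ is transversal to the orbit of type $u$ in $\CB\times\CB$. Dually, we must show that a $g$-invariant linear form $\xi$ on the Lie algebra is zero if it vanishes on $\operatorname{Lie}B$ for some $B\in\CB_u(g)$. If $\xi$ vanishes at both ends of a minimal gallery, it vanishes along the gallery. So it vanishes along a gallery through $B,gB,g^2B,\dots$, and along every gallery obtained from it by braid moves. One of these contains two opposite Borel subgroups, so $\xi=0$.

(2) This follows from (1) by fibering over partial flag varieties and by Deligne--Lusztig reduction, as in \cite[\S\S5.3--5.4]{He}.

(3) The variety $\CB_{\le u}(g)$ is nonempty. It is the intersection of the graph of $g$ with an orbit closure, so all its components have dimension at least $\ell(u)$. Now apply (2) to all $u'\le u$.
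\end{proof}

\begin{lemma}\label{cox}
Let $c$ be a Coxeter element, $B\in\CB_c(g)$ and $B_1\in\CB_1(g)$. Then $B$ and $B_1$ are opposite. In particular, $g$ is regular if $\CB_c(g)\neq\emptyset$.
\end{lemma}

\begin{proof}
Let $y=\pos(B_1,B)$, so that $\pos(B_1,gB)=\theta(y)$. Following the gallery from $B$ to $gB$, we get $\theta(y)=yc'$ for a subword $c'$ of $c$, and each omitted letter is a right descent of the preceding partial product.

For a $\theta$-orbit $O$, let $\omega_O$ be the sum of its fundamental weights. The function $y\mapsto\<\rho^\vee,y\omega_O\>$ is $\theta$-invariant, and right multiplication by $s\in\mathbb S$ changes its value if and only if $s\in O$. Hence $c'=1$. So $\theta(y)=y$ and the descent set of $y$ meets every orbit, which gives $y=w_0$. The projective variety $\CB_1(g)$ thus lies in an affine cell, and is finite.
\end{proof}

\begin{lemma}\label{rank1}
If $\theta$ is transitive on $\mathbb S$, then $\CB_1(g)$ is finite or an irreducible curve.
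\end{lemma}

\begin{proof}
Replacing $g$ by a power, we reduce to $\mathrm{PGL}_2$, where the claim is clear, or to an outer automorphism of $\mathrm{PGL}_3$. Suppose $B_0\neq B_1$ are fixed. They are opposite, and $\CB_1(g)\smallsetminus\{B_1\}\cong U^g$, where $U$ is the unipotent radical of $B_1$. The eigenvalues of $g$ on $U/Z(U)$ are $\pm\zeta$ for some $\zeta$. If $\zeta^2\neq1$, then $U^g$ is trivial or equals $Z(U)$. If $\zeta^2=1$, then $g$ is pinned and $U^g$ is a connected curve (it is $Z(U)$ in characteristic $2$).
\end{proof}

\subsection{Irreducible components}

\begin{proposition}\label{comp}
Let $g$ be regular, $u$ of full support, and $c\le u$ a Coxeter element. Every irreducible component of $\CB_c(g)$ lies in exactly one irreducible component of $\CB_{\le u}(g)$. The resulting map from the components of $\CB_c(g)$ to those of $\CB_u(g)$ is surjective.
\end{proposition}

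\begin{proof}
Fix $B_1\in\CB_1(g)$, with unipotent radical $U$, and an opposite Borel subgroup $B_0$. Put $T=B_0\cap B_1$. Write $g=nh$, with $n\in U$ and $h$ an automorphism fixing $B_0$ and $B_1$. Let $\Theta$ be the $T$-conjugacy class of $h$. The variety $\Xi=U\Theta$ is stable under conjugation by $B_1$. Put
\[
\Xi_y=\{g'\in\Xi;\ \pos(B_0,g'B_0)=y\}=(U\cap B_0\dot yB_0)\times\Theta.
\]
The closure $\bar\Xi_u$ is irreducible and normal, because Schubert varieties are.

(a) \emph{The regular elements of $\Xi$ form a single open $B_1$-orbit $\Xi^\circ$, which contains $\Xi_c$.} Regularity is an open condition. By Lemmas \ref{lus}(3) and \ref{cox}, an element of $\Xi$ is regular if and only if it is $U$-conjugate into $\Xi_c$. Now $U\cap B_0\dot cB_0$ is the product of the punctured simple root subgroups occurring in $c$. These roots are independent on the stabilizer $T^\theta$ of $h$, so $T$ is transitive on $\Xi_c$.

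(b) \emph{Every component of $\CB_u(g)$ meets the open $B_1$-orbit $\CB^\circ$ of $\CB$.} Let $\CB^y$ be the cell of Borel subgroups in position $y$ from $B_1$. For $B\in\CB^y$, let $m$ be the dimension of $\{B'\in\CB^{\theta(y)};\ \pos(B,B')=u\}$. The map $\Xi\to\CB^{\theta(y)}$, $g'\mapsto g'B$, is $U$-equivariant. Hence the variety of pairs $(g',B)\in\Xi\times\CB^y$ with $\pos(B,g'B)=u$ has dimension $\dim\Xi+m$. By (a), $\dim(\CB_u(g)\cap\CB^y)\le m$. If $m=\ell(u)$, then the Demazure product of $y$ and $u$ is $\theta(y)$. Comparing lengths, $\theta(y)=y$ and all letters of $u$ are descents of $y$. So $y=w_0$, and (b) follows from Lemma \ref{lus}(3).

Consider $q:B_1\to\Xi^\circ$, $k\mapsto k\i gk$. Up to a universal homeomorphism, it is a torsor under the stabilizer of $g$. Since $\bar\Xi_u\cap\Xi^\circ$ is normal and irreducible, the components of its preimage are pairwise disjoint and each maps onto it. So each of them meets $q\i(\Xi_c)$. Via $k\mapsto kB_0$, this preimage is a $T$-torsor over $\CB_{\le u}(g)\cap\CB^\circ$. Therefore the components of $\CB_{\le u}(g)\cap\CB^\circ$ are pairwise disjoint and each meets $\CB_c(g)$. Since $\CB_c(g)\subset\CB^\circ$ by Lemma \ref{cox}, the proposition follows from (b).
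\end{proof}

\begin{remark}
A count like (b) is used by He and La \cite{HL} to show that regular classes meet Bruhat cells of full support in irreducible varieties. The main theorem of the preprint \cite{HL} asserts further that $\CB_u(g)$ is irreducible, but this can fail. Take $g=J\oplus(-J)\in\mathrm{Sp}_4(\mathbb C)$, with $J\in\mathrm{SL}_2$ regular unipotent. For one Coxeter element $c$, the variety $\CB_c(g)$ consists of the flags $\<z\>\subset\<z,gz\>$ with $z$ a cyclic vector orthogonal to $gz$. In suitable coordinates the last condition is $z_2^2=z_4^2$, so there are two components. The irreducibility is quoted in \cite{He25}, so we use Proposition \ref{comp} in place of the component count given there.
\end{remark}

\section{Affine Springer fibers}

\subsection{Parahoric level}\label{par}
Let $(u,x,K)$ be a standard triple, and put
\[
Y_{K,x}(\g)=\{g\CP_K;\ g\i\g g\in\CP_K\dot x\CP_K\}.
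\]
Conjugation by $\dot x$ induces an automorphism of the reductive quotient of $\CP_K$. Let $y=g\CP_K$ be a point of $Y_{K,x}(\g)$. Up to left and right factors in the pro-unipotent radical of $\CP_K$, we can write $g\i\g g=l\dot x$, with $l$ in the subgroup generated by $\bT(L)\cap\CI$ and the affine root subgroups of $W_K$. Let $g_y$ be the automorphism of the reductive quotient induced by $l\dot x$. For every $u'\in W_K$, the fiber of $Y_{u'x}(\g)\to Y_{K,x}(\g)$ over $y$ is $\CB_{u'}(g_y)$; compare \cite[\S6.4]{He}.

In particular, $Y_x(\g)\to Y_{K,x}(\g)$ is proper and surjective. So $Y_{ux}(\g)\neq\emptyset$ implies $Y_x(\g)\neq\emptyset$. The \emph{regular locus}, where $g_y$ is regular, is open in $Y_{K,x}(\g)$.

\subsection{Hodge--Newton decomposition}\label{HNsec}
Let $\bM$ be the centralizer of $\nu_x$ and $\CI_M=\CI\cap\breve M$. The following is a case of \cite[Theorem 4.4]{He}. We include a proof valid for every $\kk$.

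\begin{proposition}\label{HN}
Let $x$ be straight. Then $\dot x$ normalizes $\CI_M$, and every element of $\CI\dot x\CI$ is $\CI$-conjugate into $\dot x\CI_M$. If $\g\in\dot x\CI_M$, then $\nu(\g)=\nu_x$ and $Y_x(\g)=Y^{\bM}_x(\g)$.
\end{proposition}

\begin{proof}
The alcoves $x^n\fa$, $n\in\mathbb Z$, lie on a minimal gallery. A power of $x$ preserves each wall of $\bM$, so this gallery crosses no such wall. Hence $\dot x$ normalizes $\CI_M$.

Let $\g'\in\CI\dot x\CI$. The alcoves $\g'^n\fa$ also lie on a minimal gallery, hence in an apartment. As $L$ is complete, $\CI$ is transitive on the apartments containing $\fa$. So after conjugation we have $\g'^n\fa=x^n\fa$ for all $n$. Then $\dot x\i\g'\in\bigcap_n\dot x^n\CI\dot x^{-n}$, which is $\CI_M$ by the Iwahori decomposition.

If $\g\in\dot x\CI_M$, then some $\g^n$ is the product of an element of $\CI_M$ and a central element of $\breve M$ representing $t^{n\nu_x}$. Thus $\nu(\g)=\nu_x$. Finally, any point of $Y_x(\g)$ has a representative $g$ with $g\i\g g\in\dot x\CI_M$. Then $g$ centralizes $\nu_x$, so $g\in\breve M$.
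\end{proof}

Since $\g$ lies in some double coset, \S\ref{DL} and \S\ref{par} give a straight $x$ with $Y_x(\g)\neq\emptyset$. By the proposition, $(\kappa(x),\bar\nu_x)=(\kappa(\g),\nu_\g)$ for any such $x$. Hence:
\begin{enumerate}
\item[(a)] \emph{For straight $x$, $Y_x(\g)\neq\emptyset$ if and only if $x\in C$. Up to isomorphism, $Y_\g:=Y_x(\g)$ is independent of the straight element $x\in C$.}
\end{enumerate}
In a standard triple, $x$ permutes the simple affine roots of $K$, so they are invariant under translation by $\nu_x$. They are therefore simple affine roots of $\bM$, and $\CP_K=(\CP_K\cap\breve M)\CI$. With \S\ref{par} this gives:
\begin{enumerate}
\item[(b)] \emph{If $(u,x,K)$ is standard and $\g\in\dot x\CI_M$, then $Y_{ux}(\g)=Y^{\bM}_{ux}(\g)$.}
\end{enumerate}

\subsection{Equidimensionality}
The next proof adapts the argument with lines in \cite[\S4]{KL}. It needs no topological Jordan decomposition.

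\begin{proposition}\label{equi}
$Y_\g$ is equidimensional.
\end{proposition}

\begin{proof}
By Proposition \ref{HN}, we may assume that $x=\tau\in\Omega$. Then $Y=Y_\g\cap\Fl^0$ is the variety of alcoves fixed by $\g$. We show that its local dimension is constant.

The relative position of two fixed alcoves commutes with $\tau$. By induction on its length, it is a length-additive product of elements $w_O$, with $O\subset\tS$ a spherical $\tau$-orbit. The corresponding intermediate alcoves are unique, hence fixed. So it suffices to take $z,z'\in Y$ in position $w_O$ and a component $Z$ through $z$, and to show that $\dim_{z'}Y\ge\dim Z$.

The pairs $(z_1,z_2)\in Z\times\Fl$ in position $w_O$ form an affine space bundle of rank $\ell(w_O)$ over $Z$, on which $\g$ acts fiberwise. The fixed locus is locally defined by $\ell(w_O)$ equations. It therefore has a component $Z_1$ through $(z,z')$ with $\dim Z_1\ge\dim Z$.

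If the second projection $Z_1\to Y$ is generically finite onto its image, we are done. Otherwise its fiber over $z'$ is infinite. Then $Z$ contains infinitely many points of the fiber of $Y\to\breve G/\CP_O$ through $z'$. This fiber is an irreducible curve by Lemma \ref{rank1}. So it lies in $Z$, and $z'\in Z$.
\end{proof}

\section{The Steinberg map}

\subsection{Setting}
In this section we assume \eqref{plus}. Let $\Delta_1,\dots,\Delta_r$ be the $\Gamma$-orbits in $\Delta$. Let $L_j$ be the field of definition of a chosen root in $\Delta_j$, and put $\varpi_j=\sum_{i\in\Delta_j}\omega_i$. These restrict to the fundamental weights of $\Sigma$, and they are integral on $X_*(\bT)_\Gamma$. By Kottwitz \cite[Theorem 1.9.2]{Ko}, with $\{\cdot\}$ the fractional part,
\begin{equation}\label{kot}
\textstyle\sum_j\{\<\nu_\g,\varpi_j\>\}=\frac12\dfc(b).
\end{equation}
Let $\chi_i$ be the character of the simple module of highest weight $\omega_i$. Together they give a map
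\[
\chi:\breve G_\ssc\g\longrightarrow\fc=\{(a_i)\in(L^{\rm sep})^\Delta;\ a_{\varsigma i}=\varsigma(a_i)\text{ for }\varsigma\in\Gamma\}\cong\textstyle\prod_jL_j.
\]
The geometric fiber of $\chi$ through a regular semisimple element is a single $\bG_\ssc$-conjugacy class, with a torus as stabilizer \cite[\S6]{St65}. Since $H^1(L,-)$ vanishes on tori, the rational points of this fiber form one $\breve G_\ssc$-class.

For $\lambda\in V$ put $\fc_\lambda=\{(a_i)\in\fc;\ v(a_i)\ge-\<\lambda,\omega_i\>\}$. The \emph{dimension} of a coset of a lattice in $\fc$ is the length of that lattice relative to $\fc_0$. Put $\zeta=\<\nu_\g,\sum_i\omega_i-\rho\>$. If $\lambda-\nu_\g$ lies in the span of the coroots, then
\begin{equation}\label{lattice}
\textstyle\dim\fc_\lambda=\sum_j\lfloor\<\lambda,\varpi_j\>\rfloor=\<\lambda,\rho\>+\zeta-\sum_j\{\<\lambda,\varpi_j\>\}.
\end{equation}

Let $\CI_m$ be the congruence subgroups of $\CI_\ssc$. Let $H_n$ be those of the parahoric subgroup $H_0$ of $\bH(L)$. Suppose that $A\subset\breve G_\ssc\g$ is bounded and right $\CI_m$-stable, and that $A/\CI_m$ is constructible. We put $\dim A=\dim(A/\CI_m)-\dim(\CI_\ssc/\CI_m)$, and we define irreducible components through $A/\CI_m$. We do the same in $\breve G_\ssc$ and $\bH(L)$, with $\dim H_0=0$.

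Let $\CC$ be a finite union of $\CI$-double cosets with $\kappa(\CC)=\kappa(\g)$. Its elements $\dot w$ can be chosen in $\breve G_\ssc\g$. Then $\CC^\flat=\CC\cap\breve G_\ssc\g$ is the union of the corresponding $\CI_\ssc$-double cosets, and $\dim\CC^\flat=\dim\CC/\CI$.

We use the inverse function theorem in the following form. Let $\psi$ run through a bounded family of germs of analytic isomorphisms at $0$, with bounded inverse differentials. Let $\Lambda$ run through a bounded family of lattices. Then for all large $m$, $\psi$ maps $\e^m\Lambda$ bijectively onto $\e^md\psi(\Lambda)$, and induces bijective morphisms on truncations.

\begin{lemma}\label{ball}
For large $n$, $\chi$ maps $\g H_n$ bijectively onto a coset $B_n$ of a lattice in $\fc$, and
\[
\dim B_n=\dim H_n-d(\g)+\delta(\g)+\zeta.
\]
\end{lemma}

\begin{proof}
Let $(\lambda_k)$ be a basis of $X^*(\bH)$. On $\bH$, the Jacobian of $(\chi_i)$ with respect to the $d\log\lambda_k$ is the Weyl denominator up to sign \cite[\S8]{St65}. Writing $\g$ over $\bar L$ as a central element times an element of $\bH$, we see that the Jacobian at $\g$ has valuation $\frac12d(\g)-\zeta$.

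Let $(e_l)$ be an $\CO$-basis of the Lie algebra of the N\'eron model of $\bH$. The theorem of Chai, Yu and de Shalit \cite[Theorems 11.3 and 12.1]{CY} says that $v(\det(d\lambda_k(e_l)))=\frac12a(\bH)$. By the conductor-discriminant formula, the matrix of coordinates of an $\CO$-basis of $\fc_0$ has determinant of valuation $\frac12a(\bT_\ssc)$. Hence
\[
\dim B_n=\dim H_n-\tfrac12d(\g)+\zeta-\tfrac12a(\bH)+\tfrac12a(\bT_\ssc).
\]
Finally, $a(\bT_\ssc)-a(\bH)=a(\bT)-a(\bT_\g)$.
\end{proof}

\subsection{A Weyl integration formula}\label{weylsec}
Fix $\CC$, and put $Y=Y_\CC(\g)\cap\Fl^0$. Take $n$ so large that Lemma \ref{ball} applies and $Y_\CC(\g h)=Y_\CC(\g)$ for all $h\in H_n$. Put $A=\CC^\flat\cap\chi\i(B_n)$. For $Z\subset Y$, let $\tilde Z$ be its preimage in $\breve G_\ssc$. The map
\[
\Phi:\tilde Y\times H_n\longrightarrow A,\qquad (g,h)\longmapsto g\i\g hg,
\]
is surjective. Its fibers are the orbits of $\bH(L)$, acting on $\tilde Y$ by left translation. Put $A_Z=\Phi(\tilde Z\times H_n)$.

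\begin{proposition}\label{weyl}
If $Z\subset Y$ is locally closed, of finite type and $H_0$-stable, then
\[
\dim A_Z=\dim Z+\dim H_n-d(\g).
\]
\end{proposition}

\begin{proof}
Write $\mathfrak g_\ssc=\fh\oplus\mathfrak m$, where $\mathfrak m$ is the sum of the root spaces of $\bH$. Choose an analytic chart $\varphi$ from a neighborhood of $0\in\mathfrak g_\ssc$ to $\breve G_\ssc$, tangent to the identity and carrying $\fh$ into $\bH(L)$. For $h\in H_n$ and small $(\eta,\xi)\in\fh\oplus\mathfrak m$, put
\[
\psi_h(\eta,\xi)=(\g h)\i\varphi(\xi)\i\g h\,\varphi(\eta)\varphi(\xi).
\]
Its differential is $(\eta,\xi)\mapsto\eta+(1-\Ad(\g h)\i)\xi$, whose determinant has valuation $d(\g)$.

Let $\Lambda$ and $\Lambda_H$ be the Lie algebras of the group schemes of $\CI_\ssc$ and $H_0$. The lattices $\Lambda_g=\Ad(g)\Lambda$, $g\in\tilde Z$, form a bounded family. So for $m$ large, independent of $(g,h)$, the map $\psi_h$ is a bijection from the lattice $\Lambda'=d\psi_h\i(\e^m\Lambda_g)$ onto $g\CI_mg\i$. The length of $\Lambda'$ relative to $\Lambda_g$ is $\dim\CI_m+d(\g)$. For $m$ large we also have $\varphi(\xi)g\in g\CI_\ssc$ and $\varphi(\eta)\in H_n$ on $\Lambda'$. Moreover
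\[
\Phi(\varphi(\xi)g,h\varphi(\eta))=\Phi(g,h)\cdot g\i\psi_h(\eta,\xi)g.
\]
Hence $A_Z$ is right $\CI_m$-stable. The preimage of $\Phi(g,h)\CI_m$ in $\tilde Z\times H_n$ is a finite union of left $\bH(L)$-translates of
\[
F=\{(h'\varphi(\xi)g,\,h\varphi(\eta));\ h'\in H_0,\ (\eta,\xi)\in\Lambda'\},
\]
and this parametrization of $F$ is injective.

Let $F_m\subset F$ be the part where $h'\in H_m$. Translate it on the right by $(g,h)\i$. The result is the image of the lattice $\e^m\Lambda_H\oplus\Lambda'$ under a chart of $\breve G_\ssc\times\bH(L)$ whose differential only permutes the summands $\fh,\fh,\mathfrak m$. Thus $\dim F_m$ is the length of this lattice relative to $\Lambda_H\oplus\Lambda_g$, namely $\dim H_m+\dim\CI_m+d(\g)$. The set $F$ maps to $H_0/H_m$, with left translates of $F_m$ as fibers. So $\dim F=\dim\CI_m+d(\g)$.

The map $\tilde Z\times H_n\to A/\CI_m$ factors through a finite truncation, and we have shown that all its nonempty fibers have this dimension. So its image $A_Z/\CI_m$ is constructible, of dimension $\dim Z+\dim H_n-\dim\CI_m-d(\g)$.
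\end{proof}

The set $A$ is the union of finitely many $A_Z$, with $Z$ a component of $Y$. If $Z$ and $Z'$ lie in different $\bH(L)$-orbits, then $A_Z\cap A_{Z'}=A_{Z\cap\bH(L)Z'}$ has smaller dimension than $A_Z$. Therefore:
\begin{enumerate}
\item[(a)] \emph{$\dim Y=\dim A-\dim H_n+d(\g)$. If $A$ has only one top-dimensional component, then $\bH(L)$ is transitive on $\Top Y$.}
\end{enumerate}

\subsection{The lower bound}

\begin{proposition}\label{lower}
Let $\CC$ be a double coset of a standard parahoric subgroup. Let $\lambda\in V$ satisfy $\nu_{\g'}\le\lambda$ for all regular semisimple $\g'\in\CC$. Then every irreducible component of $Y_\CC(\g)$ has dimension at least
\[
\textstyle\beta=\dim\CC/\CI-\<\lambda,\rho\>+\sum_j\{\<\lambda,\varpi_j\>\}+\delta(\g).
\]
\end{proposition}

\begin{proof}
We may assume that $Y\neq\emptyset$. The valuations of the eigenvalues show that $\chi(\g')\in\fc_\lambda$ for regular semisimple $\g'\in\CC^\flat$. By continuity, $\chi(\CC^\flat)\subset\fc_\lambda$. For $n$ large we have $B_n\subset\fc_\lambda$. Then, for $m$ large, $A/\CI_m$ is a fiber of a morphism from the irreducible variety $\CC^\flat/\CI_m$ to the quotient of $\fc_\lambda$ by the lattice of $B_n$. By \eqref{lattice} and Lemma \ref{ball}, every component of $A$ therefore has dimension at least
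\[
\dim\CC^\flat-\dim\fc_\lambda+\dim B_n=\beta+\dim H_n-d(\g).
\]

For $\g'\in A$, let $D(\g')$ be the local dimension of $Y_\CC(\g')$ at the base point of $\Fl$. Thus $D(\Phi(g,h))=\dim_{g\CI}Y$. By Lemma \ref{finite}, one Schubert variety $Z_0$ contains all components of all the $Y_\CC(\g')$ through the base point. For $m$ large, $\CI_m$ acts trivially on $Z_0$. So the varieties $Y_\CC(\g')\cap Z_0$ form a family of finite type over $A/\CI_m$, and $D$ is upper semicontinuous.

Let $A'$ be a component of $A$. For some component $Z$ of $Y$, the set $A_Z\cap A'$ is dense in $A'$. Then $\dim Z\ge\beta$ by Proposition \ref{weyl}, and $D\ge\dim Z$ on $A_Z$. By semicontinuity, $D\ge\beta$ on all of $A'$. Hence $Y$ has local dimension at least $\beta$ at every point.
\end{proof}

\subsection{A cross-section}
Let $a_1,\dots,a_r$ be the simple relative roots, with reflections $s_j$, and let $c=s_1\cdots s_r$. For $\mu$ regular and dominant, $\ell(t^\mu c)=\<\mu,2\rho\>-r$ and $f(t^\mu c)=0$.

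\begin{proposition}\label{slice}
Let $\mu$ be dominant and sufficiently regular, with $\kappa(\mu)=\kappa(\g)$, and let $w=t^\mu c$. Then $Y_w(\g)$ is nonempty of dimension $\<\mu,\rho\>+\delta(\g)$, and $\breve T_\g$ is transitive on $\Top Y_w(\g)$. This holds for every choice of the special vertex $v_0$.
\end{proposition}

\begin{proof}
Take $\CC=\CI\dot w\CI$. Let $\fc_\mu^+\subset\fc_\mu$ be the sublattice defined by strict inequalities; it has codimension $r$. For $\mu$ regular enough and $n$ large, $B_n\subset\fc_\mu^+$. We prove the following claim.
\begin{enumerate}
\item[$(*)$] \emph{$A$ is nonempty, has codimension $\dim\fc^+_\mu-\dim B_n$ in $\CC^\flat$, and has only one top-dimensional component.}
\end{enumerate}
The proposition follows from $(*)$ by \S\ref{weylsec}(a), Lemma \ref{ball} and \eqref{lattice}.

\emph{Step 1: restriction to a slice.} Let $t\in\bT(L)\cap\breve G_\ssc\g$ represent $t^\mu$. Choose $\dot s_j\in\CK$ in the group $\bG_j$ generated by the root subgroups $\mathbf U_{\pm a_j}$. Let $U^\pm$ be the groups of $L$-points of the unipotent radicals of the standard opposite Borel subgroups. Put
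\begin{gather*}
\CU_j=\dot s_j(\CI\cap\mathbf U_{-a_j}(L))\dot s_j\i,\qquad \CU=\textstyle\prod_j\CU_j,\qquad \st(\mathbf n)=n_1\dot s_1\cdots n_r\dot s_r\quad(\mathbf n\in\CU),\\
N_-=\CI\cap U^-\cap\dot cU^-\dot c\i,\qquad N_+=\CI\cap U^+,\qquad T_0=\CI\cap\bT_\ssc(L).
\end{gather*}
Let $\CK_m$ be the congruence subgroups of $\CK_\ssc$. By the Iwahori decomposition, the product map
\[
N_-\times\CU\times T_0\times N_+\longrightarrow\dot c\,\CI_\ssc,\qquad(n_-,\mathbf n,t_0,n_+)\longmapsto n_-\st(\mathbf n)t_0n_+,
\]
is bijective, and it is bijective modulo each $\CK_m$. Consider its perturbation
\[
\Psi(n_-,\mathbf n,t_0,n_+)=(t\i n_+\i t)\,n_-\st(\mathbf n)t_0\,(tn_-\i t\i)\,n_+.
\]
If $\mu$ is regular enough, the two bracketed factors lie in $\CK_1$, and their classes modulo $\CK_{m+1}$ depend only on $n_\pm$ modulo $\CK_m$. By successive approximation, $\Psi$ too is bijective, and bijective modulo each $\CK_m$. Moreover
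\[
t\Psi=g\i\bigl(t\st(\mathbf n)t_0\bigr)g,\qquad\text{where } g=(tn_-\i t\i)n_+\in\CI_\ssc.
\]
So $t\Psi$ identifies $N_-\times A_1\times N_+$ with $A\cap\dot w\CI_\ssc$, where
\[
A_1=\{(\mathbf n,t_0)\in\CU\times T_0;\ \chi(t\st(\mathbf n)t_0)\in B_n\}.
\]
The map $A\to\CI\dot w\CI/\CI$ is equivariant for conjugation by $\CI_\ssc$, which is transitive on the target. Hence $A$ and $A_1$ have the same codimension. Every top-dimensional component of $A$ is the closure of the set of $\CI_\ssc$-conjugates of $t\st(\mathbf n)t_0$, with $(\mathbf n,t_0)$ in a top-dimensional component of $A_1$.

\emph{Step 2: the highest weight coefficients.} Let $y_i(\mathbf n)$ be the diagonal matrix coefficient of $\st(\mathbf n)$ on the highest weight line of the module with character $\chi_i$. If $i\in\Delta_j$, then $\bG_k$ fixes the highest weight vector and its dual for $k\neq j$. So $y_i(\mathbf n)$ is the corresponding coefficient of $n_j\dot s_j$. We use the description of root subgroups in \cite[\S\S4.1--4.3]{BT}.

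If $2a_j$ is not a root, then $\bG_j=\operatorname{Res}_{L_j/L}\mathrm{SL}_2$. The upper left entry of $n_j\dot s_j$ identifies $\CU_j$ with the maximal ideal of $L_j$. So if the relative root system is reduced, $y:\CU\to\fc_0^+$ is an isomorphism.

Otherwise $\bG$ is of type ${}^2\!A_{2r}$, split by a quadratic extension $E$, and $\bG_r=\mathrm{SU}_3$. Then
\[
\CU_r=\{(z_1,z_2)\in E\times\eta\mathfrak m_E;\ \mathrm N(z_1)+\operatorname{Tr}(z_2)=0\}
\]
for some $\eta\in E^\times$, and the upper left entry is $z_2/\eta$. Choose an $\CO$-linear splitting of the trace on $\eta\mathfrak m_E$ and rescale. The map $\CU_r\to\mathfrak m_E$ becomes $\mathrm N\times\mathrm{id}:\CO_E\times\CO\to\CO\times\CO$.

Let $E^1$ be the kernel of the norm, and consider $\mathrm N\i(a+\e^m\CO)$. If $v(a)\ge m$, this is $\mathfrak m_E^m$. If $v(a)=k<m$, it is a translate of $\mathrm N\i(1+\e^{m-k}\CO)$ by an element of $E$-valuation $k$. The norm is a surjective homomorphism on units. So in both cases the set has codimension $m$ in $\CO_E$, and $E^1$ permutes its components transitively.

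For $z\in E^1$, let $t_z\in\bT_\ad(L)$ be the element on which the two roots in $\Delta_r$ take the values $z$ and $\bar z$, and the other simple roots the value $1$. It commutes with all $\dot s_j$ and with $\CU_j$ for $j<r$. It acts on $\CU_r$ by $(z_1,z_2)\mapsto(zz_1,z_2)$. So the action of $E^1$ is induced by conjugation by elements of the Iwahori subgroup $\CI_\ad$. In the reduced case we put $E^1=1$. In all cases:
\begin{enumerate}
\item[(b)] \emph{The preimage under $y$ of a coset of $\e^m\fc_0^+$ in $\fc_0^+$ is nonempty and has the same codimension as this coset. The group $E^1$ permutes its components transitively.}
\end{enumerate}

\emph{Step 3: the Steinberg map on the slice.} Let $f_{i,\lambda}(\mathbf n)$ be the trace of the block of $\st(\mathbf n)$ on the $\lambda$-weight space. Then
\[
\chi_i(t\st(\mathbf n)t_0)=\omega_i(tt_0)\Bigl(y_i(\mathbf n)+\sum_{\lambda<\omega_i}(\lambda-\omega_i)(tt_0)\,f_{i,\lambda}(\mathbf n)\Bigr).
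\]
Each $f_{i,\lambda}$ is a polynomial in the coordinates $(y_k)_{k\in\Delta}$, independent of $\mu$. This is clear in the reduced case. In the other case, $f_{i,\lambda}$ is invariant under the torus of the $t_z$, so it involves $z_1$ and $\bar z_1$ only through $z_1\bar z_1=-z_2-\bar z_2$.

The coefficients $(\lambda-\omega_i)(tt_0)$ tend to $0$ as $\mu$ becomes more regular, uniformly in $t_0$. So the large bracket is the sum of $y$ and a contraction of $\fc_0^+$ into $\e\fc_0^+$. Write $F(y,t_0)$ for the right-hand side. It follows that
\[
\fc_0^+\times T_0\longrightarrow\fc_\mu^+\times T_0,\qquad(y,t_0)\longmapsto(F(y,t_0),t_0),
\]
is bijective and induces bijective morphisms on all sufficiently deep truncations. Thus $F\i(B_n)$ is nonempty of codimension $\dim\fc_\mu^+-\dim B_n$, and has only one top-dimensional component.

The set $A_1$ is the preimage of $F\i(B_n)$ under $y\times\mathrm{id}$. By (b), it is nonempty, it has the same codimension, and $E^1$ permutes its top-dimensional components transitively. The connected group $\CI_\ad$ preserves every component of $A$. Now $(*)$ follows from Step 1.
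\end{proof}

\section{Comparison of dimensions}

We keep the assumption \eqref{plus}, and put $e(\g)=\<\nu_\g,\rho\>+\frac12\dfc(b)+\delta(\g)$.

\subsection{Base case: lower bound}\label{baselower}
Let $(u,x,K)$ be a standard triple with $x\in C$. By \S\ref{par} and \S\ref{HNsec}, every regular semisimple element of $\CP_K\dot x\CP_K$ has Newton point $\nu_\g$. Apply Proposition \ref{lower} with $\lambda=\nu_\g$ to $\CI\dot u\dot x\CI$ and to $\CP_K\dot x\CP_K$. By \eqref{kot} and $\ell(x)=\<\nu_\g,2\rho\>$, we get:
\begin{enumerate}
\item[(a)] \emph{Every component of $Y_{ux}(\g)$ has dimension at least $\ell(u)+e(\g)$. Every component of $Y_{K,x}(\g)$ has dimension at least $e(\g)$.}
\end{enumerate}

\subsection{Base case: upper bound}\label{baseupper}
Let $w=t^\mu c$ be as in Proposition \ref{slice}. Since $Y_w(\g)\ne\emptyset$, there is a path $p$ of $w$ with $Y_p\neq\emptyset$. Let $(u,x,K)$ be its end; then $x\in C$. By \S\ref{baselower}(a),
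\begin{equation}\label{chain}
\ell_I+\ell_{II}+\ell(u)+e(\g)\le\dim Y_p\le\<\mu,\rho\>+\delta(\g).
\end{equation}
Using \eqref{path} and $\ell(w)=\<\mu,2\rho\>-r$, the inequality between the outer terms becomes
\[
\ell_I+\ell(u)\le r-\dfc(b)=f(x).
\]

On the other hand, let $k\le\ell(u)$ be the number of $\Ad(x)$-orbits in $K$. A vector fixed by the finite parts of $x$ and of one reflection from each orbit is fixed by the finite part of $ux$. So by \eqref{path},
\[
f(x)\le f(ux)+k\le\ell_I+\ell(u).
\]
All these inequalities are therefore equalities. We obtain the following statement, whose analog for $X_w(b)$ is in \cite{HNY}.
\begin{enumerate}
\item[(b)] \emph{For such a path, $u$ is a Coxeter element of $(W_K,\Ad(x))$, $\dim Y_p=\dim Y_w(\g)$, and $\dim Y_{ux}(\g)=\ell(u)+e(\g)$.}
\end{enumerate}

By Lemma \ref{cox}, the regular locus of $Y_{K,x}(\g)$ is nonempty. Its preimage in $Y_x(\g)$ is open and maps onto it with finite fibers. So it has dimension $\dim Y_\g$, by Proposition \ref{equi}. By Lemma \ref{lus}(3), $\dim Y_{ux}(\g)\ge\ell(u)+\dim Y_\g$. Hence $\dim Y_\g\le e(\g)$. With \S\ref{baselower}(a) for $K=\emptyset$, we conclude that
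\[
\dim Y_\g=e(\g).
\]

\begin{proposition}\label{base}
Let $(u,x,K)$ be any standard triple. If $x\notin C$, then $Y_{ux}(\g)=\emptyset$. If $x\in C$, then $Y_{K,x}(\g)$ is equidimensional of dimension $e(\g)$, and its regular locus is dense. Moreover, $Y_{ux}(\g)$ is then nonempty and equidimensional of dimension $\ell(u)+e(\g)$, and each of its components dominates a component of $Y_{K,x}(\g)$.
\end{proposition}

\begin{proof}
The first assertion follows from \S\ref{par} and \S\ref{HNsec}(a). Let $x\in C$. The variety $Y_x(\g)$ has dimension $e(\g)$ and maps onto $Y_{K,x}(\g)$, with positive-dimensional fibers outside the regular locus. So $\dim Y_{K,x}(\g)\le e(\g)$, and the nonregular locus has dimension less than $e(\g)$. With \S\ref{baselower}(a), this proves the assertions on $Y_{K,x}(\g)$.

By Lemma \ref{lus}, the fibers of $Y_{ux}(\g)\to Y_{K,x}(\g)$ are empty or of dimension $\ell(u)$, and they are nonempty over the regular locus. The remaining assertions follow from \S\ref{baselower}(a).
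\end{proof}

\subsection{Reduction procedure}
Let $w\in\tW$ be arbitrary, and let $p$ be a path of $w$ ending in $(u,x,K)$. By Proposition \ref{base} and \S\ref{ADLV}(a), the pieces of $Y_w(\g)$ and $X_w(b)$ indexed by $p$ are both empty if $x\notin C$. If $x\in C$, both are nonempty, of dimensions
\[
\ell_I+\ell_{II}+\ell(u)+e(\g)\qquad\text{and}\qquad\ell_I+\ell_{II}+\ell(u).
\]
Taking the maximum over $p$ proves Theorem \ref{main}(1) and (2).

\begin{remark}\label{sharp}
Let $\g\in\mathrm{SL}_2(L)$ be regular unipotent. It fixes a horoball in the tree. Among the fixed vertices, it moves a neighbor only at the boundary ones, and these all have the same type. So $Y_s(\g)=\emptyset$ for one of the two simple reflections $s$, whereas $X_s(1)\neq\emptyset$ for both. Thus Theorem \ref{main}(1) fails for regular elements that are not semisimple.
\end{remark}

\subsection{The affine Grassmannian}\label{grsec}
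The preimage of $Y_\mu(\g)$ in $\Fl$ is the union of the $Y_w(\g)$ with $w\in W_0t^\mu W_0$. It is a bundle over $Y_\mu(\g)$ with fiber $\CK/\CI$. The same holds for $X_\mu(b)$. So Theorem \ref{main} and \S\ref{ADLV}(b) give the nonemptiness criterion in Theorem \ref{gr}, together with
\[
\dim Y_\mu(\g)=\dim X_\mu(b)+e(\g)=\<\mu,\rho\>+\delta(\g).
\]
By this criterion, Proposition \ref{lower} applies to $\CC=\CK t^\mu\CK$ with $\lambda=\mu$. We have $\dim\CC/\CI=\<\mu,2\rho\>+\dim\CK/\CI$, and the $\<\mu,\varpi_j\>$ are integers. So every component of $Y_\mu(\g)$ has dimension at least $\<\mu,\rho\>+\delta(\g)$. This proves Theorem \ref{gr}(1).

\section{Irreducible components}

\subsection{Very special triples}
Let $(u,x,K)$ be a standard triple with $x\in C$, and let $\bM$ be the centralizer of $\nu_x$. We call $K$ \emph{very special} if $\ell(w_K)$ is maximal among the $\Ad(x)$-stable spherical sets of simple reflections of $\breve M$. By \cite[Proposition 2.2.5]{HZZ}, this means that the parahoric subgroup of $J_b$ of type $K$ is very special.

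\begin{proposition}\label{vs}
If $K$ is very special, then $\breve T_\g$ is transitive on the irreducible components of $Y_{ux}(\g)$.
\end{proposition}

\begin{proof}
\emph{Step 1: reduction to Coxeter elements.} Choose a Coxeter element $c'\le u$ of $(W_K,\Ad(x))$. By Proposition \ref{base}, the components of $Y_{ux}(\g)$ and of $Y_{c'x}(\g)$ are the Galois orbits of components of their geometric generic fibers over $Y_{K,x}(\g)$. These fibers are $\CB_u(g)$ and $\CB_{c'}(g)$, with $g$ regular. The surjection in Proposition \ref{comp} is defined by inclusion, so it commutes with the Galois action and with $\breve T_\g$. It therefore suffices to treat $u=c'$. All Coxeter elements of $(W_K,\Ad(x))$ are related by twisted cyclic shifts (\cite[\S7]{Sp} and \cite[\S3]{HN12}), so it suffices to treat any one of them.

By \S\ref{HNsec}(b) and \S\ref{simple}, we may assume that $\bM=\bG$, that $x=\tau\in\Omega$, and that \eqref{plus} holds.

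\emph{Step 2: one very special subset.} Let $w=t^\mu c$ be as in Proposition \ref{slice}. By \S\ref{baseupper}(b), some path $p$ of $w$ ends in a triple $(c_0,\tau,K_0)$ with $c_0$ a Coxeter element, and has $\dim Y_p=\dim Y_w(\g)$. By Proposition \ref{slice}, $\breve T_\g$ is transitive on the components of $Y_{c_0\tau}(\g)$.

We check that $K_0$ is very special, as in \cite{HNY}. Since $\mu$ is regular, every element of $wW_0$ is minimal in its coset in $W_0\backslash\tW$. So a point of $X_w(b)$ is determined by its image $z$ in $X_\mu(b)$: it is the alcove at $z$ nearest to $b\sigma(z)$. Thus $X_w(b)\to X_\mu(b)$ is injective. By Theorem \ref{main}(2) and Proposition \ref{slice}, $\dim X_w(b)=\<\mu,\rho\>+\delta(\g)-e(\g)=\dim X_\mu(b)$. So a component of the piece of $X_w(b)$ indexed by $p$ has the same stabilizer as a top-dimensional component of $X_\mu(b)$. By \S\ref{ADLV}(a) and (b), $K_0$ is very special.

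\emph{Step 3: all very special subsets.} There is an automorphism $\iota$ of the affine Coxeter diagram that commutes with $\tau$ and carries $K_0$ to $K$. This is read off from the diagrams; compare \cite[\S1.1]{HZZ}. If $\tau$ acts trivially, the very special subsets are the complements of the special vertices. In type $\tilde A$ they are the complements of single orbits. In the remaining cases they have the following types, and form one orbit under the length-zero elements of the split adjoint group.
\[
\begin{array}{c|c|c|c|c}
\tilde B_n&\tilde C_n&\tilde D_n&\tilde E_6&\tilde E_7\\ \hline
D_n&C_{n/2}^2\ (n\text{ even}),\ A_{n-1}\ (n\text{ odd})&D_{n-1},\ A_{n-1}\text{ or }D_{(n-1)/2}^2&D_4&E_6
\end{array}
\]
The three entries for $\tilde D_n$ correspond to $\tau$ of vector type, of spin type with $n$ even, and of order $4$.

The automorphism $\iota$ acts on $W_\af\tau$. The element $\iota(w)$ has the form required in Proposition \ref{slice} for the special vertex $\iota(v_0)$, and we may take $\mu$ regular enough for both vertices. The path $\iota(p)$ of $\iota(w)$ ends in $(\iota(c_0),\tau,K)$, and its piece is nonempty by Proposition \ref{base}. By \S\ref{baseupper}(b) and Proposition \ref{slice}, $\breve T_\g$ is transitive on the components of $Y_{\iota(c_0)\tau}(\g)$.
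\end{proof}

\subsection{Counting components}
The top-dimensional components of $Y_w(\g)$ and of $X_w(b)$ come from the same paths, namely those with $x\in C$ for which $\ell_I+\ell_{II}+\ell(u)$ is maximal. By \S\ref{ADLV}(a), each such path contributes one $J_b$-orbit, with stabilizer of type $K$. It contributes at least one $\breve T_\g$-orbit, and exactly one if $K$ is very special, by Proposition \ref{vs}. This proves Theorem \ref{main}(3).

Apply the same argument to all the paths of all $w\in W_0t^\mu W_0$, using the bundles of \S\ref{grsec}. By \S\ref{ADLV}(b), every path that contributes to $\Top X_\mu(b)$ has $K$ very special. Hence
\[
\sharp\bigl(\breve T_\g\backslash\Top Y_\mu(\g)\bigr)=\sharp\bigl(J_b\backslash\Top X_\mu(b)\bigr)=m_\mu(\lambda_\g).
\]
Since $Y_\mu(\g)$ is equidimensional, this proves Theorem \ref{gr}(2).

\end{document}
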